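\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{rmk}[dfn]{Remark}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{emp}[dfn]{Example}
\newtheorem{prp}[dfn]{Proposition}
\newenvironment{prf}{\noindent {\it Proof} \ }{\hfill $\Box$\medskip}

\newcommand{\p}{\partial}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Fab}{\mathsf{F}}
\newcommand{\FZ}{\mathsf{FZ}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Res}{\operatorname*{Res}}

\title{The equivalence of Faber's classical relations\\ and the Faber--Zagier relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Faber obtained relations among the $\kappa$ classes on $\M_g$ from the vanishing of Chern classes on powers of the universal curve. We prove that, in every genus and every degree, they span the same space as the Faber--Zagier relations. This was conjectured by Pandharipande and Pixton.
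\end{abstract}

\section{Introduction and results}

Faber's conjectures on the tautological ring $R^*(\M_g)$ grew out of the following construction \cite{Fa}. Let $p_1,\dots,p_d$ be points on a smooth curve $C$ of genus $g\geq 2$. If $d>2g-2$, the restriction map
\[
H^0(C,\omega_C)\longrightarrow H^0(C,\omega_C|_{p_1+\dots+p_d})
\]
is injective. Its cokernels form a bundle of rank $d-g$ on the $d$-th fibre power $\mathcal C_g^d$ of the universal curve, whose Chern classes vanish in degrees greater than $d-g$. Multiplying these by cotangent and diagonal classes and pushing forward to $\M_g$ gives relations among the $\kappa$ classes. We call them the {\em classical relations}.

A second, explicit family of relations was found by Faber and Zagier. It was proved by Pandharipande and Pixton \cite{PP} by means of the virtual class of stable quotients; see \cite{PPZ,Ja1} for later proofs. On the strength of Faber's computer calculations, Pandharipande and Pixton conjectured that the two families are equivalent in all genera \cite[Conjecture 3]{PP}. The recent survey \cite{La} lists as open whether the classical relations generate the Faber--Zagier relations, and we know of no earlier proof of either inclusion for general $g$. We prove both.

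To state the result, fix $g\geq 2$ and let $\Lambda=\bigoplus_r\Lambda^r=\Q[\kappa_1,\kappa_2,\dots]$, with $\deg\kappa_k=k$ and the conventions $\kappa_0=2g-2$, $\kappa_{-1}=0$. For a series $f=e^{c/t}(f_0+f_1t+\cdots)$ with $f_0$ invertible, put
\begin{equation}\label{K}
K(f)=f_0^{\,2-2g}\exp\Big(-\sum_{k\geq1}\kappa_k\,[t^k]\log f\Big)=\sum_{r\geq0}K_r(f),
\end{equation}
where $K_r$ is the part of degree $r$ in the $\kappa$'s. For constants $\lambda,\mu\neq0$ we have
\begin{equation}\label{scale}
K_r\big(\lambda f(\mu t)\big)=\lambda^{2-2g}\mu^r K_r(f).
\end{equation}

\paragraph{The classical relations.} We use the form given to them in \cite[Theorem 2]{PP}. Take variables $z_{i,j}$ with $i\geq1$, $j\geq i-1$. For a monomial $z^\sigma=\prod z_{i,j}^{\sigma_{i,j}}$ write
\[
\ell(\sigma)=\sum i\,\sigma_{i,j},\qquad |\sigma|=\sum j\,\sigma_{i,j}.
\]
With $B_{2k}$ the Bernoulli numbers, let
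\[
\Theta=(1+x)^{-1-1/t},\qquad \mathcal D=\sum_{i,j}z_{i,j}\,t^j(x\p_x)^i,\qquad
G(t)=\exp\Big(\sum_{k\geq1}\frac{B_{2k}\,t^{2k-1}}{2k(2k-1)}\Big).
\]
The classical relations of degree $r$ are the polynomials
\begin{equation}\label{classical}
[x^dz^\sigma]\,K_r\big(G\,e^{\mathcal D}\Theta\big),\qquad d>2g-2,\quad |\sigma|<r+g .
\end{equation}

\paragraph{The Faber--Zagier relations.} Let
\begin{gather*}
A(t)=\sum_{k\geq0}\frac{(6k)!}{(3k)!(2k)!}\,t^k,\qquad
B(t)=\sum_{k\geq0}\frac{(6k)!}{(3k)!(2k)!}\,\frac{6k+1}{6k-1}\,t^k,\\
\Psi(t,p)=(1+tp_3+t^2p_6+\cdots)A(t)+(p_1+tp_4+t^2p_7+\cdots)B(t).
\end{gather*}
For a partition $\tau=(\tau_1,\dots,\tau_m)$ with no part congruent to $2$ modulo $3$, put $R_{r,\tau}=[p^\tau]K_r(\Psi)$. The Faber--Zagier relations of degree $r$ \cite[Theorem 1]{PP} are the $R_{r,\tau}$ with
\begin{equation}\label{FZrange}
|\tau|\leq n,\quad |\tau|\equiv n \ \ (\mathrm{mod}\ 2),\qquad\text{where } n:=3r-g-1 .
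\end{equation}

\begin{dfn}
We denote by $\Fab^r_g\subset\Lambda^r$ the linear span of the polynomials \eqref{classical}, and by $\FZ^r_g\subset\Lambda^r$ the linear span of the $R_{r,\tau}$ satisfying \eqref{FZrange}.
\end{dfn}

\begin{thm}\label{main}
For all $g\geq2$ and $r\geq0$,
\[
\Fab^r_g=\FZ^r_g .
\]
Furthermore, $\Fab_g=\bigoplus_r\Fab_g^r$ is an ideal, it is generated by the relations \eqref{classical} with $d=2g-1$, and it contains $\Lambda^r$ for all $r\geq g$.
\end{thm}

Our argument does not assume that the Faber--Zagier relations hold on $\M_g$. It therefore gives a proof of them which uses no virtual class. It also determines how far Faber's method reaches.

\begin{cor}
The classical relations span all relations in $R^*(\M_g)$ for $g\leq23$ and for $g=25$. For $g=24$, the additional relation of degree $12$ which holds in the Gorenstein quotient of $R^*(\M_{24})$ is not a consequence of the classical relations, however many points $d$ are used.
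\end{cor}
Indeed, the same statements are known for the Faber--Zagier relations. For $g\leq 24$ they are Faber's computations reported in \cite{PP}, and for $g=25$ it is a theorem of Pixton \cite{Pi}. Whether the relations are complete for every $g$ is a different conjecture \cite[Conjecture 2]{PP}, which we do not address.

The method has a parallel in Bertola and Yang's work on the extended $r$-reduced KP hierarchy \cite{BY}. They write the wave function as a Fourier--Laplace integral, trade the string operator in the times for a first order operator in one variable, and express the resulting constraints as residues at infinity. We treat $G\,e^{\mathcal D}\Theta$ as a wave function in a similar way. The classical relations become residues of rational $1$-forms on the curve $X=y+1/y$. The residue theorem moves them to the turning points $y=\pm1$, where the integral reduces to the Airy integral, the simplest Pearcey integral of \cite{BY}.

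That poles at a simple degeneration of critical points are governed by $A$ and $B$ is not new. It underlies the work of Ionel \cite{Io} and the analysis of stable quotients in \cite{PP}, and Janda \cite{Ja2} established it for generically semisimple cohomological field theories. See also \cite{BJP}. What we add is the integral representation of the classical relations, the observation that Faber's inequality $|\sigma|<r+g$ removes the one remaining residue, and the converse inclusion.

In Section 2 we construct the wave function and study the string actions on it. In Section 3 we pass to the turning points and prove $\Fab_g^r\subset\FZ_g^r$. In Section 4 we prove the opposite inclusion. Since all the subspaces are defined over $\Q$, we extend scalars to $\C$ without change of notation.

\section{The wave function of the classical relations}

Let $S(w)$ be holomorphic near a point $y$ with $S'(y)=0$ and $S''(y)\neq0$. Let $\omega(w,t)$ be a formal series in $t$ with coefficients holomorphic near $y$. We write $\langle\omega\rangle_{S,y}$ for the formal saddle point expansion at $y$ of
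\[
\frac1{\sqrt{2\pi t}}\int e^{(S(w)-S(y))/t}\,\omega(w,t)\,dw .
\]
We recall its standard properties.
\begin{itemize}
\item[(i)] It equals $(-S''(y))^{-1/2}$ times a series $\omega(y,0)+O(t)$ whose coefficients are polynomials in $1/S''(y)$ and in the derivatives of $S$ and $\omega$ at $y$. By \eqref{scale}, the sign of the square root does not affect $K$.
\item[(ii)] It is invariant under changes of the variable of integration, and $\langle t\p_w\omega+S'\omega\rangle_{S,y}=0$.
\item[(iii)] If $S$ and $\omega$ depend holomorphically on parameters, then $e^{S(y)/t}\langle\omega\rangle_{S,y}$ may be differentiated under the integral sign.
\end{itemize}
Introduce times $u_{i,j}$, with $i\geq1$ and $j\geq i-1$, and let
\[
U=\sum_{i,j}u_{i,j}\,t^{j-i}w^i=\frac{U_-(w)}{t}+U_+(w,t),
\]
where $U_+$ collects the terms with $j\geq i$. Each coefficient considered below involves finitely many times, so we may take the others to be zero. By (iii), $\langle e^U\rangle_{S,y}$, expanded in powers of $u$, is the Taylor series of
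\begin{equation}\label{deform}
e^{c(u)/t}\,\langle e^{U_+}\rangle_{S+U_-,\;y(u)} .
\end{equation}
Here $y(u)$ is the critical point of $S+U_-$ near $y$, and $c(u)$ is the change of the critical value. In particular $K(\langle e^U\rangle_{S,y})$ is defined.

Take $S_0=\log w-Xw$. Euler's integral and Stirling's series give
\begin{equation}\label{moments}
\langle w^i\rangle_{S_0,1/X}=X^{-1-i}\,G(t)\prod_{k=1}^i(1+kt).
\end{equation}
We call $\psi(X;u)=\langle e^U\rangle_{S_0,1/X}$ the {\em wave function}. By \eqref{moments} there are $F_{r,\sigma}\in\Lambda^r$ such that
\begin{equation}\label{F}
K_r(\psi(X;u))=\sum_\sigma F_{r,\sigma}\,X^{2g-2-\ell(\sigma)}\,u^\sigma .
\end{equation}
Call the pair $(r,\sigma)$ {\em admissible} if
\[
\ell(\sigma)\geq2g-1\qquad\text{and}\qquad|\sigma|\leq r+g-1 .
\]

\begin{lem}\label{wave}
The space $\Fab^r_g$ is spanned by the $F_{r,\sigma}$ with $(r,\sigma)$ admissible. Those with $\ell(\sigma)=2g-1$ have the same span as the relations \eqref{classical} with $d=2g-1$.
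\end{lem}
\begin{prf}
Put $X=-(1+x)/x$ and $\theta=w\p_w$. For every polynomial $\chi$,
\begin{equation}\label{transfer}
G\cdot\chi(x\p_x)\,\Theta=\Theta\,X\,\big\langle e^{-w/t}\chi(\theta)e^{w/t}\big\rangle_{S_0,1/X}.
\end{equation}
It suffices to check this for the falling factorial of degree $i$. Then $\chi(x\p_x)=x^i\p_x^i$, and by \eqref{moments} both sides equal $G\,\Theta\,(tX)^{-i}\prod_{k\leq i}(1+kt)$.

Let $\mathcal D'=\sum z_{i,j}t^j\theta^i$ and $V_s=t\log(e^{s\mathcal D'}e^{w/t})$. Then $V_0=w$ and
\[
\p_sV_s=\sum_{i,j}z_{i,j}\,t^{j-i+1}\big(t\theta+(\theta V_s)\big)^i\cdot1 .
\]
By induction on the order in $z$, every coefficient of $V_1$ lies in $w\,\Q[w,t]$. Hence $(V_1-w)/t=U$ for certain series $u_{i,j}=u_{i,j}(z)$ without constant term.

The series $(V_1-w)/t$ is unchanged when $w,t,z_{i,j}$ are multiplied by $\lambda,\lambda,\lambda^{-j}$. So $u_{i,j}(z)$ contains only monomials $z^\sigma$ with $|\sigma|=j$. The linear part of $z\mapsto u$ is unitriangular, because $e^{-w/t}\theta^ie^{w/t}$ is a monic polynomial of degree $i$ in $w/t$. Thus $z\mapsto u$ is an invertible formal change of variables which preserves $|\sigma|$, and we may extract $u^\sigma$ instead of $z^\sigma$ in \eqref{classical}.

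Now \eqref{transfer} gives $G\,e^{\mathcal D}\Theta=\Theta X\psi(X;u)$, so that
\[
K_r\big(G\,e^{\mathcal D}\Theta\big)=\sum_\sigma F_{r,\sigma}\,(-x)^{\ell(\sigma)}(1+x)^{2g-2-\ell(\sigma)}\,u^\sigma .
\]
For $d>2g-2$, the coefficient of $x^d$ in $x^\ell(1+x)^{2g-2-\ell}$ is nonzero exactly when $2g-1\leq\ell\leq d$. Both claims follow.
\end{prf}

We turn to the string actions. Let $Z(u)=K(\psi(1;u))=\sum_{r,\sigma}F_{r,\sigma}u^\sigma$. Write $\p_{i,j}=\p/\p u_{i,j}$ for $i\geq1$, and let $\p_{0,j}$ be multiplication by $-\kappa_j$.

\begin{prp}\label{string}
For all $i\geq1$ and $j\geq i-1$ we have $L_{i,j}Z=0$, where
\[
L_{i,j}=\p_{i,j}-\p_{i-1,j-1}-i\,\p_{i-1,j}-\sum_{i',j'}i'\,u_{i',j'}\,\p_{i+i'-1,\,j+j'} .
\]
\end{prp}
\begin{prf}
Read $\p_{0,j}$ for the moment as multiplication by $t^j$. Then, at $X=1$,
\[
L_{i,j}\,e^U=-(t\p_w+S_0')\big(t^{j-i}w^ie^U\big),
\]
so $L_{i,j}\psi(1;u)=0$ by (ii). Dividing by $\psi$ gives a linear identity among powers of $t$ and first derivatives of $\log\psi$. Replace each $t^k$ in it by $-\kappa_k$ and multiply by $Z$.
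\end{prf}

\begin{lem}\label{ideal}
The space $\Fab_g$ is an ideal, and it is generated by the relations with $d=2g-1$. It is spanned by the admissible $F_{r,\sigma}$ with $\sigma_{1,0}=0$.
\end{lem}
\begin{prf}
Let $(r,\sigma)$ be admissible and $j\geq1$. Take the coefficient of $u^\sigma$ in the degree $r+j$ part of $L_{1,j}Z=0$. It expresses $\kappa_jF_{r,\sigma}+\kappa_{j-1}F_{r+1,\sigma}$ through polynomials $F_{r+j,\sigma'}$ with $|\sigma'|=|\sigma|+j$ and $\ell(\sigma')\geq\ell(\sigma)$. These pairs are admissible, and so is $(r+1,\sigma)$. Since $\kappa_0$ is a scalar, induction on $j$ gives $\kappa_jF_{r,\sigma}\in\Fab_g$.

If $\sigma_{i,j}>0$, the equation $L_{i,j}Z=0$ expresses $F_{r,\sigma}$ as a linear combination of terms $\kappa_aF_{r-a,\sigma'}$ with
\[
a\geq0,\qquad \ell(\sigma')=\ell(\sigma)-1,\qquad |\sigma'|\leq|\sigma|-a .
\]
If $\ell(\sigma)>2g-1$, the pairs $(r-a,\sigma')$ are again admissible. So the ideal is generated by the admissible $F_{r,\sigma}$ with $\ell(\sigma)=2g-1$.

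For $(i,j)=(1,0)$ this equation reads $\sigma_{1,0}F_{r,\sigma}=(\ell(\sigma)-2g+1)F_{r,\sigma'}$, where $u^\sigma=u_{1,0}u^{\sigma'}$. Either the right side is zero or $(r,\sigma')$ is admissible. This proves the last claim.
\end{prf}

\section{Residues, turning points and Airy integrals}

We now set $u_{1,0}=0$ and $u_{2,1}=\frac12$. The phase becomes
\[
S(w)=\log w+\tfrac12w^2-Xw,
\]
and its critical points $w=y$ form the rational curve
\[
X=y+1/y,\qquad -S''(y)=y^{-2}-1 .
\]
There are two points $y=0,\infty$ over $X=\infty$, and two turning points $y=\pm1$. We abbreviate $\langle\,\cdot\,\rangle_{S,y}$ to $\langle\,\cdot\,\rangle_y$.

Call $\sigma$ {\em reduced} if $\sigma_{1,0}=\sigma_{2,1}=0$. From now on $U$ contains only the remaining times. For reduced $\sigma$ define
\[
H_{r,\sigma}(y)=[u^\sigma]\,K_r\big(\langle e^U\rangle_y\big).
\]
Give $w$ and $X$ {\em weight} $1$, and $t$ weight $2$. The monomial $t^{j-i}w^i$ has weight $2j-i$, so we put
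\[
\wt(\sigma)=2|\sigma|-\ell(\sigma).
\]
To describe the point $y=\infty$, let $\langle\,\cdot\,\rangle^\nu$ be the expansion for the phase $\nu\log w+\frac12w^2-w$, with $\nu$ small, at the critical point near $w=1$. At $\nu=0$ it is Gaussian:
\begin{equation}\label{gauss}
\langle\omega\rangle^0=\pm\sqrt{-1}\;\mathsf E\,\omega,\qquad \mathsf E\,\omega:=e^{-t\p_w^2/2}\,\omega\,\big|_{w=1}.
\end{equation}

\begin{lem}\label{rational}
The function $H_{r,\sigma}$ is rational, has no poles outside $\{0,\pm1,\infty\}$, and satisfies $H_{r,\sigma}(-y)=(-1)^{\wt(\sigma)}H_{r,\sigma}(y)$. Near $y=0$,
\begin{equation}\label{atzero}
H_{r,\sigma}=\sum_{N\geq0}2^{-N}F_{r,\sigma(N)}\,X^{2g-2-\ell(\sigma)-2N},\qquad u^{\s(N)}:=u^\sigma u_{2,1}^N .
\end{equation}
Near $y=\infty$,
\begin{equation}\label{atinfty}
H_{r,\sigma}=X^{\wt(\sigma)-2r}\,Q_{r,\sigma}(X^{-2}),\qquad Q_{r,\sigma}(\nu):=[u^\sigma]K_r\big(\langle e^U\rangle^\nu\big).
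\end{equation}
Moreover, $Q_{r,\sigma}(0)=0$ if $\wt(\sigma)<2r$.
\end{lem}
\begin{prf}
The function $H_{r,\sigma}$ is $(y^{-2}-1)^{g-1}$ times a polynomial in the coefficients of the series $\langle w^i\rangle_y/\langle1\rangle_y$ and in the $[t^k]\log\langle1\rangle_y$, $k\geq1$. By (i), these lie in $\Q[y^{\pm1},(1-y^2)^{-1}]$. The symmetry follows from the substitution $(w,X)\mapsto(-w,-X)$.

The substitution $w\mapsto w/X$ turns $S$, up to a constant, into $\log w-w+\frac12X^{-2}w^2$. It sends the critical point near $0$ to the one near $1$. Taylor expansion in $X^{-2}$, together with \eqref{deform} and \eqref{F}, gives \eqref{atzero}. Likewise the substitution $(w,t)\mapsto(Xw,X^2t)$ produces the phase of $\langle\,\cdot\,\rangle^\nu$ with $\nu=X^{-2}$, and \eqref{scale} gives \eqref{atinfty}.

Finally, $\mathsf E(t^{j-i}w^i)$ has degree at most $(2j-i)/2$ in $t$. So $[u^\sigma]\log\mathsf Ee^U$ has degree at most $\wt(\sigma)/2$ in $t$. Therefore $[u^\sigma]K(\mathsf Ee^U)$ has degree at most $\wt(\sigma)/2$ in the $\kappa$'s.
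\end{prf}

\begin{prp}\label{move}
The space $\Fab^r_g$ is spanned by the residues
\[
\Res_{y=1}\,X^kH_{r,\sigma}\,dX,
\]
where $\sigma$ is reduced, $k\geq0$, and $k+\wt(\sigma)$ is odd and at most $2r-1$.
\end{prp}
\begin{prf}
Let $k+\wt(\sigma)$ be odd, and define the integer $N$ by $\ell(\sigma)+2N=2g-1+k$. By \eqref{atzero}, the residue of $X^kH_{r,\sigma}\,dX$ at $y=0$ is $-2^{-N}F_{r,\sigma(N)}$ if $N\geq0$, and zero otherwise. We have
\[
\ell(\sigma(N))=2g-1+k,\qquad 2|\sigma(N)|=k+\wt(\sigma)+2g-1 .
\]
Thus $(r,\sigma(N))$ is admissible exactly when $k\geq0$ and $k+\wt(\sigma)\leq2r-1$. By Lemma \ref{ideal}, the residues at $y=0$ in this range span $\Fab^r_g$.

In the same range, Lemma \ref{rational} gives $X^kH_{r,\sigma}=O(X^{-3})$ at $y=\infty$, so there is no residue there. The form is invariant under $y\mapsto-y$, so its residues at $1$ and $-1$ agree. Hence its residue at $0$ is $-2$ times its residue at $1$.
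\end{prf}

Consider next the Airy phase
\[
S_\zeta(q)=\zeta q-\tfrac13q^3,\qquad\zeta=\Delta^2,
\]
with the critical point $q=\Delta$. Put $T=t/(576\Delta^3)$. Give $q,\zeta,t$ the {\em orders} $1,2,3$.

\begin{lem}\label{airy}
Let $\omega$ be a power series in $t$ with coefficients holomorphic near $q=\zeta=0$. Then
\begin{equation}\label{AB}
\langle\omega\rangle_{S_\zeta,\Delta}=(2\Delta)^{-1/2}\big(\alpha(\zeta,t)\,A(T)+\Delta\,\beta(\zeta,t)\,B(T)\big),
\end{equation}
where $\alpha=\sum\alpha_k(\zeta)t^k$ and $\beta=\sum\beta_k(\zeta)t^k$ have coefficients holomorphic at $\zeta=0$. They depend $\C[[t]]$-linearly on $\omega$, and holomorphically on any parameters in $\omega$.

If $\omega=t^aq^e+(\text{terms of higher order})$ with $e\in\{0,1\}$, then, as a series in $T$,
\begin{equation}\label{leading}
(2\Delta)^{1/2}\langle\omega\rangle_{S_\zeta,\Delta}=576^a\Delta^{3a+e}\big(T^aC_e(T)+O(\Delta)\big),\qquad C_0=A,\quad C_1=-B .
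\end{equation}
\end{lem}
\begin{prf}
With $q=\Delta(1+3\eta)$, the exponent $(S_\zeta(q)-S_\zeta(\Delta))/t$ becomes $-(\eta^2+\eta^3)/(64T)$. Expand the cubic term and use the Gaussian moments $(\frac12)_k(64T)^k$ of $\eta^{2k}$, where $(\frac12)_k$ is the rising factorial. This gives
\[
(2\Delta)^{1/2}\langle1\rangle=\sum_{k\geq0}\frac{(\frac12)_{3k}}{(2k)!}(64T)^k=A(T),\qquad
(2\Delta)^{1/2}\langle\eta\rangle=-\sum_{k\geq0}\frac{4k}{6k-1}\,\frac{(\frac12)_{3k}}{(2k)!}(64T)^k .
\]
Hence $(2\Delta)^{1/2}\langle q\rangle=-\Delta B(T)$.

In general, Weierstrass division gives $\omega=\omega_0+\omega_1q+(\zeta-q^2)\omega_2$, with $\omega_0$ and $\omega_1$ independent of $q$. By (ii) we may replace the last term by $-t\p_q\omega_2$. Iterating, we obtain \eqref{AB}. Each step is $\C[[t]]$-linear and homogeneous with respect to the order, which gives \eqref{leading}.
\end{prf}

Suppose that $\alpha_0(0)\neq0$. Then the right side of \eqref{AB} equals $(2\Delta)^{-1/2}\alpha_0\Psi(T,p)$, where
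\[
p_s=\Delta^s\hat p_s(\zeta),\qquad\hat p_{3k}=576^k\alpha_k/\alpha_0,\qquad\hat p_{3k+1}=576^k\beta_k/\alpha_0 .
\]
By \eqref{scale}, for every function $\varphi(\zeta)$ holomorphic at $0$ and for small $\Delta$,
\begin{equation}\label{local}
K_r\big(\langle\omega\rangle_{S_\zeta,\Delta}\big)\,\varphi\,d\zeta
=\frac{2^{g}}{576^{r}}\sum_\tau R_{r,\tau}\,\Delta^{|\tau|-n}\;\big(\varphi\,\alpha_0^{2-2g}\,\hat p^{\,\tau}\big)(\Delta^2)\;\frac{d\Delta}{\Delta}.
\end{equation}
A term of this sum can have a residue at $\Delta=0$ only if $n-|\tau|$ is even and nonnegative. These are exactly the conditions \eqref{FZrange}.

\begin{prp}\label{first}
For all $r$ we have $\Fab^r_g\subset\FZ^r_g$.
\end{prp}
\begin{prf}
At $w=1$, $X=2$ we have $S'=S''=0$ and $S'''=2$. We apply the theorem of Chester, Friedman and Ursell \cite{CFU}, that is, the versality of the unfolding $S_\zeta$. Near $(w,X,u)=(1,2,0)$ it provides a holomorphic coordinate $q=q(w;X,u)$ and holomorphic functions $\zeta(X,u)$, $c(X,u)$ such that
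\begin{equation}\label{normal}
S(w)+U_-(w)=\zeta q-\tfrac13q^3+c,\qquad q(1;2,0)=\zeta(2,0)=0 .
\end{equation}
Differentiate in $X$ and compare the terms linear in $q$ at $(X,u)=(2,0)$. This gives $\p_X\zeta=-\p w/\p q\neq0$ at the base point. So $X$ is a holomorphic function of $(\zeta,u)$.

Let $X$ run twice around a small fixed circle centred at $2$, and follow one of the two critical points near $w=1$. For small $u$ this is a loop in the $\Delta$-plane which winds once around $0$. Apply \eqref{local} with $\omega=e^{U_+}\p w/\p q$ and $\varphi=X^k\p X/\p\zeta$. We find
\[
\frac1{2\pi\sqrt{-1}}\oint X^k\,K_r\big(\langle e^{U_+}\rangle_{S+U_-,\,y(u)}\big)\,dX\ \in\ \FZ^r_g
\]
for all small $u$. By \eqref{deform}, the coefficient of $u^\sigma$ in the Taylor series of the left side is $\Res_{y=1}X^kH_{r,\sigma}\,dX$. We conclude by Proposition \ref{move}.
\end{prf}

\begin{emp}
Put $Y=1/(1-y^2)$. Then
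\[
[t]\log\langle1\rangle_y=\tfrac56Y^3-\tfrac34Y^2,\qquad
[t^2]\log\langle1\rangle_y=5Y^6-\tfrac{25}2Y^5+10Y^4-\tfrac52Y^3 .
\]
Take $g=5$ and $u^\sigma=u_{2,1}^5$. Formula \eqref{atzero} gives the classical relation
\[
F_{2,\sigma}=\tfrac{40}9\,(5\kappa_1^2-72\kappa_2).
\]
The only Faber--Zagier relation in this degree is $R_{2,\emptyset}=360\,(5\kappa_1^2-72\kappa_2)$.
\end{emp}

\section{The Faber--Zagier relations as classical relations}

It remains to obtain every Faber--Zagier relation from a classical one. Proposition \ref{move} restricts the weight of an insertion, whereas the residue at the turning point is controlled by its order. We use the polynomials
\[
2w-X,\qquad X^2-4,\qquad t .
\]
Their weights are $1,2,2$ and their orders at the turning point are $1,2,3$. Each is even or odd under $(w,X)\mapsto(-w,-X)$, so the two turning points never have to be separated.

\paragraph{Notations} For $\phi\in\C[X]$ and $\omega_1,\dots,\omega_m\in\C[w,t,X]$, define the $1$-form
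\[
\Omega_r(\phi;\omega_1,\dots,\omega_m)=\phi(X)\;[\epsilon_1\cdots\epsilon_m]\,K_r\Big(\Big\langle1+\sum_l\epsilon_l\omega_l\Big\rangle_y\Big)\,dX .
\]
It is multilinear over $\C[X]$. Its {\em weight} is the weighted degree of the product $\phi\,\omega_1\cdots\omega_m$. We call it {\em odd} if each of these factors is even or odd under $(w,X)\mapsto(-w,-X)$, and their product is odd. For a partition $\tau$ put
\[
h(\tau)=\sum_l\lfloor\tau_l/3\rfloor .
\]

\begin{lem}\label{insert}
If $\Omega_r$ is odd and has weight at most $2r-1$, then $\Res_{y=1}\Omega_r\in\Fab^r_g$.
\end{lem}
\begin{prf}
By multilinearity we may assume that $\phi=X^k$ and that the $\omega_l$ are monomials in $w$ and $t$. Let $W\leq2r-1$ be the total weight, which is odd. Write
\[
\log\Big(1+\sum_l\epsilon_l\omega_l\Big)=\sum_{a\geq0}v_at^a+U_+ ,
\]
where the $v_a$ and the times in $U_+$ are series in the $\epsilon_l$. The first sum multiplies $K$ by $\exp(-\sum v_a\kappa_a)$. So $\Omega_r$ is a linear combination of forms
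\begin{equation}\label{expand}
\kappa_{a_1}\cdots\kappa_{a_s}\,X^kH_{r-a,\sigma}\,dX,\qquad a=a_1+\dots+a_s,\quad k+\wt(\sigma)=W-2a .
\end{equation}
Since $W-2a$ is odd and at most $2(r-a)-1$, the claim follows from Proposition \ref{move} and Lemma \ref{ideal}.
\end{prf}

\begin{thm}\label{second}
If $\tau$ satisfies \eqref{FZrange} and $h(\tau)\geq r-g$, then $R_{r,\tau}\in\Fab^r_g$. In particular, $\FZ^r_g\subset\Fab^r_g$ for $r\leq g$.
\end{thm}
\begin{prf}
Write $\tau_l=3a_l+e_l$ with $e_l\in\{0,1\}$. Choose $\delta\in\{0,1\}$ so that $n-h(\tau)+\delta$ is odd, and take
\[
\omega_l=t^{a_l}(2w-X)^{e_l},\qquad\phi=X^\delta(X^2-4)^{(n-|\tau|)/2}.
\]
The form $\Omega_r$ is odd, of weight $n-h(\tau)+\delta$. The hypothesis on $h(\tau)$ says that $n-h(\tau)\leq2r-1$. As $2r-1$ is odd, the weight is also at most $2r-1$. Hence $\Res_{y=1}\Omega_r\in\Fab^r_g$ by Lemma \ref{insert}.

We compute this residue in the coordinates \eqref{normal} with $u=0$. There $\Delta$ is a local coordinate at $y=1$. For some constant $J\neq0$, and up to terms of higher order,
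\[
\p w/\p q=J,\qquad 2w-X=2Jq,\qquad X-2=-\zeta/J .
\]
By \eqref{leading} there are nonzero constants $\gamma_l$ such that
\[
(2\Delta)^{1/2}\Big\langle1+\sum_l\epsilon_l\omega_l\Big\rangle_y
=J\Big(A(T)+O(\Delta)+\sum_l\epsilon_l\,\gamma_l\,\Delta^{\tau_l}\Big(\frac{\p\Psi(T,p)}{\p p_{\tau_l}}+O(\Delta)\Big)\Big).
\]
The coefficient of $\epsilon_1\cdots\epsilon_m$ in $K_r$ is therefore a nonzero constant times
\[
\Delta^{g-1-3r+|\tau|}\big(R_{r,\tau}+O(\Delta)\big).
\]
Also $\phi\,dX$ is a nonzero constant times $\Delta^{n-|\tau|+1}(1+O(\Delta))\,d\Delta$. The two exponents add up to $-1$. So $\Omega_r$ has at most a simple pole at $y=1$, and its residue is $R_{r,\tau}$ times a nonzero constant.
\end{prf}

For $r>g$ the relations with small $h(\tau)$ are not covered by Theorem \ref{second}. We show that those which are covered already span $\Lambda^r$. For this we raise the weight to $2r+1$, so that the point $y=\infty$ contributes.

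\begin{lem}\label{infinity}
Let $r\geq g$, and let $\omega_l=t^{a_l}w^{i_l}$, $l=1,\dots,m$, be monomials with
\begin{equation}\label{count}
\sum_la_l=r-g,\qquad\sum_li_l=2g+1 .
\end{equation}
Put $\omega=1+\sum\epsilon_l\omega_l$. Then
\begin{equation}\label{gaussrel}
[\nu\,\epsilon_1\cdots\epsilon_m]\;K_r\Big(\mathsf E\,\omega+\frac\nu t\,\mathsf E(\omega\log w)\Big)\ \in\ \Fab^r_g .
\end{equation}
\end{lem}
\begin{prf}
The form $\Omega=\Omega_r(1;\omega_1,\dots,\omega_m)$ is odd, of weight $2r+1$. It is a combination of forms \eqref{expand} with $k=0$ and $\ell(\sigma)=2g+1$. By Lemma \ref{rational} it is rational and has equal residues at $\pm1$. At $y=0$ it is $O(X^{-3})\,dX$, so it has no residue there. Hence
\[
\Res_{y=\infty}\Omega=-2\Res_{y=1}\Omega .
\]

Compute the residue at $1$ from \eqref{local}, applied to the amplitude $\omega\,\p w/\p q$. The functions $\alpha_k$, $\beta_k$ are affine in $(\epsilon_1,\dots,\epsilon_m)$, and involve $\epsilon_l$ only if $k\geq a_l$. The term of $\tau$ is a power of $\alpha_0$ times one factor $\alpha_k$ or $\beta_k$ for each part $3k$ or $3k+1$ of $\tau$. In the coefficient of $\epsilon_1\cdots\epsilon_m$, the variables $\epsilon_l$ with $a_l>0$ must come from distinct factors of the latter kind, each with $k\geq a_l$. So only partitions with $h(\tau)\geq r-g$ contribute. By Theorem \ref{second}, both residues lie in $\Fab^r_g$.

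By the substitution used for \eqref{atinfty}, near $y=\infty$ we have $\Omega=X\,Q(X^{-2})\,dX$, where $Q(\nu)=[\epsilon_1\cdots\epsilon_m]K_r(\langle\omega\rangle^\nu)$. Thus $Q'(0)\in\Fab^r_g$. The derivative of the critical value at $\nu=0$ is $\log1=0$. So (iii) gives $\p_\nu\langle\omega\rangle^\nu|_{\nu=0}=t^{-1}\langle\omega\log w\rangle^0$, and \eqref{gaussrel} follows from \eqref{gauss}.
\end{prf}

We will take $N$ of the monomials $\omega_l$ equal to $w$. Up to the factor $N!$, this amounts to adding a term $bw$ to $\omega$ and extracting $b^N$. From the definition of $\mathsf E$ we have $\mathsf E1=\mathsf Ew=1$ and
\begin{equation}\label{logs}
\frac1t\,\mathsf E(\log w)=\sum_{j\geq0}c_jt^j,\qquad
\frac1t\,\mathsf E(w\log w)=-\sum_{j\geq0}\frac{c_j\,t^j}{2j+1},\qquad
c_j=\frac{(-1)^j(2j+1)!}{2^{j+1}(j+1)!}.
\end{equation}

\begin{prp}\label{third}
For $r\geq g$ we have $\Fab^r_g=\Lambda^r$.
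\end{prp}
\begin{prf}
We use induction on $r$, so assume that $\Fab_g^j=\Lambda^j$ for $g\leq j<r$. Suppose that $P$ is a nonzero linear form on $\Lambda^r$ which vanishes on $\Fab^r_g$. Write
\begin{equation}\label{P}
P(K_r(f))=\sum_{m\geq1}\frac{f_0^{\,2-2g-m}}{m!}\sum_{\substack{k_1+\dots+k_m=r\\ k_l\geq1}}P_{k_1,\dots,k_m}\,f_{k_1}\cdots f_{k_m}
\end{equation}
with symmetric coefficients. They are not all zero.

We first show that $P_r=0$ if $r>g$. For $i=0,1$, apply Lemma \ref{infinity} to
\[
\omega=1+bw+\epsilon\,t^{r-g}w^i,\qquad N=2g+1-i .
\]
Only the terms $m=1,2$ of \eqref{P} contribute to the coefficient of $\nu\epsilon$. By \eqref{logs}, after division by $c_g$ and the substitution $b\mapsto-b$, we get
\[
[b^N]\left\{\Big(\frac{-1}{2g+1}\Big)^i(1-b)^{1-2g}\,P_r+(1-b)^{-2g}\Big(1+\frac b{2g+1}\Big)P_{r-g,\,g}\right\}=0 .
\]
The coefficient of $P_{r-g,g}$ is positive in both equations. That of $P_r$ is positive for $i=0$ and negative for $i=1$. Hence $P_r=0$.

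Now let $r\geq g$ be arbitrary. Let $m$ be the least number of indices of a nonzero coefficient in \eqref{P}. Among the nonzero coefficients $P_{k_1,\dots,k_{m-1},j}$, choose one with $j$ as large as possible. When $f_0=1$, the coefficient $[t^k]\log f$ equals $f_k$ plus terms of higher degree in $f_1,f_2,\dots$. So \eqref{K} and the minimality of $m$ give
\[
P_{k_1,\dots,k_{m-1},j}=(-1)^mP(\kappa_{k_1}\cdots\kappa_{k_{m-1}}\kappa_j).
\]
We claim that $j\leq g$. If $m=1$, then $j=r$, and $r=g$ by the previous paragraph. If $m\geq2$, then $j<r$. In that case $j\geq g$ would put $\kappa_j$ in the ideal $\Fab_g$, and the chosen coefficient would vanish.

Since $\sum k_l=r-j\geq r-g$, we can choose integers $0\leq a_l\leq k_l$ with $\sum a_l=r-g$. Take
\[
\omega=1+bw+\sum_{l=1}^{m-1}\epsilon_l\,\omega_l,\qquad\omega_l=t^{a_l}w^{2(k_l-a_l)},\qquad N=2j+1 .
\]
Then \eqref{count} holds. For the series $f$ in \eqref{gaussrel}, every $f_k$ with $k\geq1$ vanishes when $\nu$ and all $\epsilon_l$ are zero. Therefore only the terms of \eqref{P} with exactly $m$ indices contribute to the coefficient of $\nu\epsilon_1\cdots\epsilon_{m-1}$. Lemma \ref{infinity} gives
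\[
[b^{2j+1}]\;(1+b)^{2-2g-m}\sum_{k_1'+\dots+k_{m-1}'+j'=r}P_{k'_1,\dots,k'_{m-1},j'}\;c_{j'}\Big(1-\frac b{2j'+1}\Big)\prod_{l=1}^{m-1}[t^{k'_l}]\,\mathsf E\,\omega_l=0 .
\]
The polynomial $\mathsf E\,\omega_l$ has degree exactly $k_l$. A nonzero term thus has $k'_l\leq k_l$ for all $l$, and so $j'\geq j$. By the maximality of $j$, only the term with $j'=j$ and $k'_l=k_l$ is left. Finally,
\[
[b^{2j+1}]\,(1+b)^{2-2g-m}\Big(1-\frac b{2j+1}\Big)\neq0,
\]
because this series has positive coefficients after $b\mapsto-b$. Hence $P_{k_1,\dots,k_{m-1},j}=0$, a contradiction.
\end{prf}

\begin{rmk}
The vanishing of $R^r(\M_g)$ for $r\geq g-1$ is Looijenga's theorem \cite{Lo}. It was derived in cohomology from the $4$-spin relations in \cite{PPZ2}, also by a triangularity argument. Neither result shows that the classical relations account for this vanishing, which is what we need here for $r>g$.
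\end{rmk}

Proposition \ref{first} gives $\Fab^r_g\subset\FZ^r_g$. The opposite inclusion is Theorem \ref{second} for $r\leq g$ and Proposition \ref{third} for $r\geq g$. Together with Lemma \ref{ideal}, this proves Theorem \ref{main}.

\end{document}
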